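\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheoremstyle{my}{1.5em}{0.5em}{\em}{}{\sc}{.}{0.5em}{}
\theoremstyle{my}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sk}{\mathbb{L}}
\newcommand{\CP}[1]{\C\mathrm{P}^{#1}}
\newcommand{\Aut}{\mathit{Aut}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\Hom}{\mathit{Hom}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\eps}{\epsilon}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}\alph{subsection}}
\renewcommand{\subsection}{\par\medskip\noindent
\refstepcounter{subsection}{\bf (\thesubsection) }}

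\begin{document}
\title{Dehn twists and braid groups \\ in closed symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic four-manifold, and
$\Aut(M)$ its symplectic automorphism group with the
$C^\infty$-topology. A Lagrangian sphere $L \subset M$ gives rise to a
Dehn twist $\tau_L$, whose square lies in the kernel of
\begin{equation} \label{eq:forget}
 \pi_0(\Aut(M)) \longrightarrow \pi_0(\Diff(M)).
\end{equation}
The model twist in $T^*S^2$ has infinite order, but a closed manifold
may provide enough room to undo its square. This happens for the
antidiagonal in $S^2 \times S^2$, and for a sphere obtained by making
two small blowups of equal size \cite[Examples 1.9 and 1.14]{lectures}.
Seidel showed that such behaviour is the exception.

\begin{theorem}[{\cite[Corollary 2.9 and Theorem 0.5]{lectures}}]
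Suppose that $M$ is minimal, not rational or ruled, and has $b_1 = 0$
and $b_2 \geq 3$. Then $[\tau_L^2] \neq 1$ for every $L$. Moreover,
\eqref{eq:forget} fails to be injective for every complete intersection
surface except $\CP{2}$ and the quadric.
\end{theorem}

This leaves open the order of $\tau_L$, and the relations between
different twists. Let $\Gamma$ be a disjoint union of Dynkin diagrams
of type $A$, $D$ or $E$. A {\em $\Gamma$-configuration} consists of
Lagrangian spheres $L_i$ indexed by the vertices, which meet
transversally in one point if the vertices are adjacent, and are
disjoint otherwise. The twists along them satisfy the braid relations
\cite[Appendix]{knotted}, so they define a representation of the
generalized braid group,
\begin{equation} \label{eq:braid}
 B_\Gamma \longrightarrow \pi_0(\Aut(M)).
\end{equation}

Here is what has been known for closed $M$. Twists have infinite order
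in certain $K3$ and Enriques surfaces \cite{graded}, and
\eqref{eq:braid} is injective for certain type $A$ configurations in
$K3$ surfaces \cite{khovanov-seidel,seidel-thomas,lectures}. Tonkonog
\cite{tonkonog} proved infinite order for the vanishing cycles in
hypersurfaces of degree $\geq 3$, and in some other divisors. The
kernel of \eqref{eq:forget} can be infinitely generated for $K3$
surfaces \cite{sheridan-smith,smirnov}. Mu\~noz-Ech\'aniz \cite{munoz}
proved infinite order for {\em every} Lagrangian sphere in a $K3$
surface, together with an abelianized form of injectivity for the pure
braid group, and asked whether \eqref{eq:braid} itself is injective
\cite[Question 1.1]{munoz}. The infinite order problem is raised again,
for a class of manifolds with $b^+ > 1$, by Du \cite[Question 1.3]{du}.

An {\em exceptional class} is the class of an embedded symplectic
sphere of square $-1$. We call $L$ {\em admissible} if $M$ is not
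diffeomorphic to $S^2 \times S^2$, and $[L] \cdot E = 0$ for all
exceptional classes $E$.

\begin{theorem} \label{th:main}
For every $\Gamma$-configuration of admissible Lagrangian spheres, the
map \eqref{eq:braid} is injective. In particular, the kernel of
\eqref{eq:forget} contains the pure braid group of type $\Gamma$.
\end{theorem}

There are no assumptions on Betti numbers, on the symplectic class, or
on the origin of the spheres. When $b_1 > 0$, the theorem rules out all
symplectic isotopies, and not only Hamiltonian ones (compare
\cite[Remark 2.12]{lectures}).

\begin{cor} \label{th:order}
(1) If $M$ is minimal and not $S^2 \times S^2$, every Dehn twist has
infinite order, and every representation \eqref{eq:braid} is faithful.
(2) If $M$ is not rational or ruled, $\tau_L$ has infinite order unless
$[L]$ is the difference of two exceptional classes.
\end{cor}

Part (1) answers Mu\~noz-Ech\'aniz's question for all minimal manifolds.
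Part (2) answers Du's, whose area hypothesis excludes differences of
exceptional classes. The exception in (2) cannot be dropped. Given two
exceptional classes, one can deform $\omega$ until their areas are
small and equal, and then their difference contains a Lagrangian sphere
whose twist has order two \cite[Example 1.14]{lectures}. So (2) is the
best possible criterion in terms of $[L]$ and the deformation class of
$\omega$.

We also obtain a result about spheres which intersect in an arbitrary
way.

\begin{theorem} \label{th:independent}
Let $L$ be admissible and $k \neq 0$. Then $[\tau_L^{2k}]$ is not a
product of elements $[\tau_V^{\pm 2}]$, taken along Lagrangian spheres
$V$ with $[V] \neq \pm [L]$ in $H_2(M;\R)$.
\end{theorem}

\begin{cor} \label{th:ci}
Let $M$ be a complete intersection surface which is not rational. Then
the subgroup of the kernel of \eqref{eq:forget} generated by squared
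Dehn twists is not finitely generated. It is not even the normal
closure of finitely many elements in the group of symplectic mapping
classes acting trivially on homology.
\end{cor}

Two things are not settled here. We do not determine the order of a
given non-admissible twist. In rational surfaces this depends on the
symplectic form; see \cite{lectures,li-li-wu}. Also, Corollary
\ref{th:ci} is about the subgroup generated by squared twists, whereas
for $K3$ surfaces \cite{munoz} shows that the whole kernel of
\eqref{eq:forget} is infinitely generated.

The idea of the proof is that Floer theory near an admissible
configuration does not see the rest of $M$. Collapse the configuration
to a quotient singularity. A Floer trajectory which escapes would
produce a rational curve through the singular point, and this is
forbidden by results of Taubes and Liu applied to the resolution. For
Lagrangian Floer homology, this locality and the algebraic theorem of
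Brav--Thomas \cite{brav-thomas} show that the kernel of
\eqref{eq:braid} is central. For fixed point Floer homology, it shows
that a single twist has infinite order. Finally, the fragility of
squared twists \cite{lectures} reduces the centre to the case of a
single twist.

Several ingredients are borrowed. Degenerating $M$ along a Lagrangian
sphere is a familiar technique \cite{hind,li-wu}. Detecting twists by
the growth of Floer homology goes back, in Liouville domains, to work
such as \cite{uljarevic}. The rank argument in Lemma \ref{th:central}
is in the spirit of Keating \cite{keating}. We use energy truncation as
in Chekanov \cite{chekanov}, Usher's boundary depth \cite{usher}, and
Ono's treatment of flux \cite{ono}.

\section{Configurations and deformations}

\subsection
The term ``rational or ruled'' always includes blowups. We need the
following facts \cite{mcduff,liu,li}. Being rational or ruled is a
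property of the underlying oriented smooth manifold. If $M$ is not
rational or ruled, its exceptional classes are pairwise orthogonal,
hence finite in number; and up to sign, they are the only classes of
smoothly embedded spheres of square $-1$.

\begin{lemma} \label{th:admissible}
(1) If $M$ contains an admissible sphere, it is not rational or ruled.
(2) If $M$ is not rational or ruled, $L$ is admissible unless $[L]$ is
the difference of two exceptional classes.
\end{lemma}

\begin{proof}
(1) There are no spherical classes of square $-2$ in $\CP{2}$, in its
one point blowup, or in a minimal ruled surface over a base of positive
genus. In $\CP{2}$ blown up at two or more points, the exceptional
classes span the homology. In a nontrivial blowup of a ruled surface
over a base of positive genus, with fibre class $F$, the spherical
classes are spanned by the exceptional classes $E_i$ and $F - E_i$. In
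the last two cases, a sphere of nonzero square cannot be orthogonal to
all exceptional classes. This leaves only $S^2 \times S^2$.

(2) Suppose that $m = E \cdot [L] \neq 0$. Then $E' = (\tau_L)_*E = E +
m[L]$ is another exceptional class. From $0 = E \cdot E' = m^2 - 1$ we
get $[L] = \pm(E' - E)$.
\end{proof}

Thus Corollary \ref{th:order} follows from Theorem \ref{th:main}. Note
also that an admissible sphere remains so under any change of
symplectic form which preserves the orientation of $M$ and keeps the
sphere Lagrangian.

\subsection \label{sec:model}
Fix a $\Gamma$-configuration, with union $\Sk$. A neighbourhood of
$\Sk$ is modelled on the plumbing $W$ of copies of $T^*S^2$ according
to $\Gamma$. This is a complete Liouville manifold with one-form
$\theta$ and skeleton $\Sk$. Each connected component is simply
connected, and is Liouville deformation equivalent to the Milnor fibre
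of a singularity $\C^2/G$, for a finite subgroup $G \subset SU(2)$. We
use two standard consequences (see
\cite{brieskorn,ohta-ono,lekili-ueda}):
\begin{itemize}
\item
$W \setminus \Sk$, with its Liouville form, can be identified with the
disjoint union of the cones $(\C^2 \setminus 0)/G$.
\item
By simultaneous resolution, the restriction of that identification to
the complement of a conical neighbourhood of $\Sk$ extends to a
diffeomorphism between $W$ and the union of the minimal resolutions of
the $\C^2/G$.
\end{itemize}
Let $\rho: W \to [0,\infty)$ be zero on $\Sk$ and a constant multiple
of $|z|^2$ on the cones, and write $W_r = \{\rho \leq r\}$. If the
constant is large enough, we can regard $W_1$ as a subset of $M$. We
are free to increase the constant later.

Let $\lambda_r$ be the Liouville flow, parametrized so that
$\lambda_r^*\theta = r\theta$. For a Lagrangian sphere $V \subset W$
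and a compactly supported automorphism $\phi \in \Aut^c(W)$, write
\[
 V^r = \lambda_r(V), \qquad \phi^r = \lambda_r \phi \lambda_r^{-1}.
\]
For small $r$ these live in $W_1$. That defines a homomorphism
$\pi_0(\Aut^c(W)) \to \pi_0(\Aut(M))$, through which \eqref{eq:braid}
factors. If $\phi$ is supported in $W_1$, write $\theta - \phi_*\theta
= df$ with $f$ supported in $W_1$. The isotopy $r \mapsto \phi^r$ is
generated by $\pm f \circ \lambda_r^{-1}$. Hence
\begin{equation} \label{eq:hofer}
 \text{the Hofer length of } (\phi^r)_{\eps \leq r \leq 1}
 \text{ is at most } \max f - \min f,
\end{equation}
no matter how small $\eps$ is.

\subsection
Squared twists can be removed from a relation by moving the symplectic
class.

\begin{lemma} \label{th:deform}
Suppose that $\tau_L^{2k}$ is isotopic in $\Aut(M)$ to a word in
$\tau_{V_1}^2,\dots,\tau_{V_m}^2$, where $[V_j] \neq \pm[L]$ in
$H_2(M;\R)$. Then there is a symplectic form $\omega'$, close to
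$\omega$ and equal to it near $L$, such that $\tau_L^{2k}$ is isotopic
to the identity in $\Aut(M,\omega')$.
\end{lemma}

\begin{proof}
All the classes have square $-2$, so no $[V_j]$ is a multiple of $[L]$.
Choose a closed two-form $\beta$ which vanishes near $L$ and has
nonzero integral over each $V_j$, and set $\omega_s = \omega + s\beta$.
By a deformation of $\phi \in \Aut(M)$ we mean a smooth family $\phi_s
\in \Aut(M,\omega_s)$, defined for small $s \geq 0$, with $\phi_0 =
\phi$.

The twist $\tau_L$ has the constant deformation. Near $V_j$, the form
$\beta$ is cohomologous to a nonzero multiple of the pullback of the
area form of $S^2$. For that model perturbation, \cite[Proposition
1.1]{lectures} provides a deformation of the squared twist, supported
near $V_j$, which is symplectically isotopic to the identity for every
$s \neq 0$. By Moser's lemma the same holds for $\omega_s$.

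Let $\phi$ be the product of $\tau_L^{2k}$ and the inverse of the given
word. Multiplying the deformations, we get a deformation $\phi_s$ which
for $s>0$ is isotopic to $\tau_L^{2k}$ in $\Aut(M,\omega_s)$. Now
follow the given isotopy from the identity to $\phi$ by the path
$(\phi_r)_{0 \leq r \leq s}$. The result is a path of diffeomorphisms
$\psi_t$ from the identity to $\phi_s$. The forms $\psi_t^*\omega_s$
are cohomologous to $\omega_s$, equal to it at both endpoints, and
uniformly close to it when $s$ is small. The parametrized Moser lemma
corrects $\psi_t$, rel endpoints, to a path in $\Aut(M,\omega_s)$.
\end{proof}

\section{Floer homology}

In this section we deduce the main theorems from Propositions
\ref{th:open} and \ref{th:closed}, which will be proved in Section
\ref{sec:curves}. Throughout, the configuration is admissible.

\subsection
For Lagrangian spheres $V_0,V_1 \subset W$, let $h(V_0,V_1)$ be the
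total dimension of their Floer homology, formed in $W$ with
coefficients in $\F_2$. It is symmetric, and $h(V,V) = 2$.

\begin{prop} \label{th:open}
Suppose that $\phi \in \Aut^c(W)$ becomes trivial in $\pi_0(\Aut(M))$.
Then $h(V_0,\phi(V_1)) = h(V_0,V_1)$ for all Lagrangian spheres
$V_0,V_1 \subset W$.
\end{prop}

\begin{lemma} \label{th:central}
The kernel of \eqref{eq:braid} is contained in the centre of
$B_\Gamma$.
\end{lemma}

\begin{proof}
We work in the $\Z$-graded derived Fukaya category of $W$ over $\F_2$.
With suitable gradings, the $L_i$ form a $\Gamma$-configuration of
$2$-spherical objects. On objects, $\tau_L$ acts as the spherical twist
$T_L$ \cite[Corollary 17.17]{book}, which is defined by an exact
triangle
\[
 \Hom^*(L,X) \otimes L \longrightarrow X \longrightarrow T_L(X).
\]
The theorem of Brav--Thomas \cite[Theorem 3.1]{brav-thomas} says that
the twists along an $ADE$ configuration of $2$-spherical objects, in
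any enhanced triangulated category over a field, generate a faithful
action $b \mapsto T_b$ of the braid group. We apply it to each
component of $\Gamma$.

Let $b$ lie in the kernel, and let $\phi$ be the corresponding product
of Dehn twists. Fix $L = L_i$ and put $X = \phi(L) \cong T_b(L)$.
Proposition \ref{th:open} gives $h(L,X) = 2$. Since $\tau_L(L) = L$, it
also gives
\[
 h(X,\tau_L(X)) = h(L,\tau_L(X)) = h(L,X) = 2.
\]
Hence the three terms in the long exact sequence
\[
 \cdots \to \Hom^*(L,X) \otimes \Hom^*(X,L) \to
 \Hom^*(X,X) \to \Hom^*(X,T_L(X)) \to \cdots
\]
have total dimensions $4$, $2$ and $2$. This forces the composition map
to have rank $2$, so it hits the identity of $X$. As $\Hom^0(X,X) =
\F_2$, there are maps $X \to L[n] \to X$ whose composition is the
identity. The composition in the other order is a nonzero element of
$\Hom^0(L,L) = \F_2$. Therefore $T_b(L) \cong L[n]$, and
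\[
 T_b T_L T_b^{-1} \cong T_{T_b(L)} \cong T_L.
\]
By faithfulness, $b$ commutes with each generator of $B_\Gamma$.
\end{proof}

\subsection \label{sec:fixed}
The centre acts on the $L_i$ by shifts, so we need a different
invariant to detect it. Let $\K$ be the field of fractions of the group
ring of $H_1(M;\Z)/\text{torsion}$ over $\F_2$, and write group
elements as $z^g$. Let $\Lambda$ be the Novikov field of series $\sum
c_j q^{d_j}$, with $c_j \in \K$ and real exponents $d_j \to \infty$.
Let $\Lambda_0$ be its valuation ring, where $d_j \geq 0$.

For $\phi \in \Aut(M)$, Floer's equation is
\begin{equation} \label{eq:floer}
 \partial_s u + J_t(\partial_t u - X_t) = 0, \qquad
 u(s,t) = \phi(u(s,t+1)).
\end{equation}
Here $X_t$ is the vector field of a Hamiltonian $H_t$, and both $H_t$
and the compatible almost complex structures $J_t$ are periodic up to
$\phi$. Join each generator, at time $t = 0$, to a base point of $M$.
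Then the path $u(\cdot,0)$ determines a class $[u] \in
H_1(M;\Z)/\text{torsion}$. Counting trajectories with weight
$q^{e(u)}z^{[u]}$, where $e(u)$ is the energy, gives a complex of free
$\Lambda_0$-modules. Since four-manifolds are semipositive, the
construction of \cite{hofer-salamon} applies; see also \cite[Section
3]{lectures}. We denote the rank of the homology by $d(\phi)$.

Suppose that two choices of $(\phi,H_t,J_t)$ are related by a
Hamiltonian isotopy of Hofer length at most $c$. Then there are
continuation maps in both directions, defined over $\Lambda_0$, whose
compositions are homotopic to $q^c$. This shows that $d$ is invariant
under Hamiltonian isotopy. It also shows the following, which is the
continuity of boundary depth \cite{usher}:
\begin{equation} \label{eq:depth}
\parbox{0.82\textwidth}{if $q^\ell$ annihilates the torsion in the
homology of one complex, then $q^{\ell+c}$ does so for the other.}
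\end{equation}
Indeed, send a torsion class across, multiply it by $q^\ell$, and send
it back.

The coefficients $z^g$ are there to make the next lemma true. It is a
version of a theorem of Ono \cite{ono}, and the proof follows his
method.

\begin{lemma} \label{th:flux}
$d(\phi)$ depends only on $[\phi] \in \pi_0(\Aut(M))$.
\end{lemma}

\begin{proof}
Two symplectic isotopies with the same starting point and the same flux
have Hamiltonian isotopic endpoints \cite{banyaga}. So it is enough to
show the following. Given $\phi$ with nondegenerate fixed points, $d$
is unchanged if we compose $\phi$ with the time one flow of some closed
one-form $\alpha$ in each sufficiently small class $a \in H^1(M;\R)$.

Choose $\alpha$ to depend linearly on $a$, and to vanish on a fixed
neighbourhood $U$ of the fixed points. Define $X_\alpha$ by
$\omega(X_\alpha,\cdot) = \alpha$, and let $\chi(t) \geq 0$ be a bump
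function on $(0,1)$ with integral $1$. Consider \eqref{eq:floer} on $\R
\times [0,1]$, with $X_t = \mu \chi(t) X_\alpha$. The values $\mu = 0$
and $\mu = 1$ compute the two numbers that we want to compare.
Functions $\mu(s) \in [0,1]$ give the continuation equations and their
homotopies. We keep all almost complex structures uniformly close to a
fixed family.

There is a $\kappa>0$ such that, for small $a$, any path $\gamma$ with
$\gamma(0) = \phi(\gamma(1))$ which is not contained in $U$ satisfies
$\|\dot\gamma - \mu\chi X_\alpha\|_{L^2} \geq \kappa$. Thus the
generators are the fixed points of $\phi$, for all $\mu$. Moreover, for
a solution $u$ and any $s$, either $\alpha$ vanishes along
$u(s,\cdot)$, or $\|\partial_s u(s,\cdot)\|_{L^2} \geq \kappa$.
Therefore, for small $a$,
\[
 \int |\chi\, \alpha(\partial_s u)| \, ds\, dt \leq
 \mathit{const} \cdot |a| \kappa^{-1} e(u) \leq e(u)/4.
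\]
Put $A(u) = \int u^*\omega$ and $I(u) = \int \chi\,\alpha(\partial_s
u)\,ds\,dt$. Because $e(u) = A(u) + \int \mu\chi\,\alpha(\partial_s
u)\,ds\,dt$, both $A(u)$ and $A(u) + I(u)$ lie between $3e(u)/4$ and
$5e(u)/4$. Both are homotopy invariants of $u$. In fact, $I(u)$ differs
from $\langle a,[u] \rangle$ by the difference of two constants
attached to the limits of $u$.

These bounds give the compactness needed to count solutions with weight
$q^{A(u)}z^{[u]}$. The counts lie in the ring $R$ of series $\sum
q^{d_j}z^{g_j}$ over $\F_2$ for which both $d_j$ and $d_j + \langle
a,g_j \rangle$ go to $+\infty$. So we get two chain homotopy equivalent
complexes over $R$. There are two injective homomorphisms $R \to
\Lambda$, sending $q^dz^g$ to $q^dz^g$ and to $q^{d + \langle a,g
\rangle}z^g$ respectively. The first turns the $\mu = 0$ complex into
the Floer complex of $\phi$. The second turns the $\mu = 1$ complex,
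after rescaling its generators, into that of the perturbed map. Hence
both numbers equal the dimension of the homology over the fraction
field of $R$.
\end{proof}

\begin{prop} \label{th:closed}
If $L$ is admissible, $d(\tau_L^{2k}) \to \infty$ as $k \to +\infty$.
\end{prop}

If $[\tau_L]$ had finite order, Lemma \ref{th:flux} would give
$d(\tau_L^{2k}) = d(\mathit{id})$ for infinitely many $k>0$. So we
have:

\begin{cor} \label{th:infinite}
The Dehn twist along an admissible sphere has infinite order in
$\pi_0(\Aut(M))$. \qed
\end{cor}

\subsection
We can now assemble the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{th:independent}]
If there were such a product, Lemma \ref{th:deform} would give a form
$\omega'$ for which $\tau_L$ has finite order. Since $L$ is still
admissible, this contradicts Corollary \ref{th:infinite}.
\end{proof}

Let $N_L$ be the subgroup generated by the $[\tau_V^2]$ with $[V] \neq
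\pm[L]$ in $H_2(M;\R)$. It is normalized by every automorphism acting
trivially on homology, in particular by $\tau_L^2$. Theorem
\ref{th:independent} says that no nontrivial power of $[\tau_L^2]$ lies
in $N_L$.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $b \neq 1$ be in the kernel. It is central by Lemma
\ref{th:central}. The braid group of a connected Dynkin diagram has
infinite cyclic centre, generated by $\Delta$ or $\Delta^2$, where
$\Delta$ is the positive lift of the longest element of the Weyl group
\cite{brieskorn-saito}. So $b^2$ is a product of elements
$\Delta^{2k}$, one for each component of $\Gamma$, and not all the
exponents are zero.

For a given component, write $\Delta = s_{i_1} \cdots s_{i_n}$ as a
reduced word in the generators, and put $p_j = s_{i_1} \cdots
s_{i_{j-1}}$. The reversed word also represents $\Delta$, so
\[
 \Delta^2 = s_{i_1} \cdots s_{i_n} s_{i_n} \cdots s_{i_1} =
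 (p_n s_{i_n}^2 p_n^{-1}) \cdots (p_1 s_{i_1}^2 p_1^{-1}).
\]
The $j$-th factor maps to the squared twist along $V_j = p_j(L_{i_j})$.
Up to sign, the classes $[V_j]$ run through the positive roots of our
component, each occurring once. The $[L_i]$ are linearly independent in
$H_2(M;\R)$, because their intersection matrix is negative definite.
Hence the spheres $V_j$, taken for all components together, have
distinct real classes up to sign.

Choose a component with $k \neq 0$, and let $L = V_1 = L_{i_1}$. Modulo
$N_L$, the image of $b^2$ is $[\tau_L^{2k}]$. That image is trivial,
which contradicts Theorem \ref{th:independent}.

For the last statement, the pure braid group is generated by conjugates
of the $s_i^2$, and squared twists are smoothly isotopic to the
identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:ci}]
Such a surface is minimal and has $p_g > 0$, so all Lagrangian spheres
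are admissible. The vanishing cycles of a Lefschetz pencil span the
primitive homology, which contains classes of positive square. The set
of classes of Lagrangian spheres is closed under the associated
reflections. If it were finite, it would be a root system and would
span a negative definite subspace. So it is infinite. Finitely many
elements of our subgroup involve only finitely many classes. If $[L]$
is not among them up to sign, their normal closure lies in $N_L$, and
does not contain $[\tau_L^2]$.
\end{proof}

\begin{example} \em
Let $a \geq 2$. The polynomial $(y-x^a)^2 + (z-y^a)^2 + z^{2a}$ has an
$A_{2a^3-1}$ singularity at the origin. Its vanishing cycles give a
chain of Lagrangian spheres in any smooth surface in $\CP{3}$ of degree
$\geq 2a$. For such a surface, the kernel of \eqref{eq:forget}
therefore contains the pure braid group on $2a^3$ strands.
\end{example}

\section{Pseudo-holomorphic curves and resolution} \label{sec:curves}

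\subsection
We start with a well-known consequence of Seiberg--Witten theory.

\begin{lemma} \label{th:spheres}
Let $X$ be a closed symplectic four-manifold which is not rational or
ruled, with any compatible almost complex structure. Then a simple
pseudo-holomorphic sphere $C$ with $c_1(C)>0$ is an embedded sphere of
square $-1$.
\end{lemma}

\begin{proof}
By the adjunction formula, the alternative is that $C \cdot C \geq 0$.
In that case $C$ has nonnegative intersection with every
pseudo-holomorphic curve. If $b^+ > 1$, the canonical class $K$ is
represented by a possibly empty or reducible curve, by Taubes
\cite{taubes} and Gromov compactness. So $K \cdot C \geq 0$, a
contradiction.

If $b^+ = 1$, pass to the minimal model and write
\[
 K = K_0 + \sum E_i, \quad [\omega] = [\omega_0] - \sum a_i E_i, \quad
 [C] = C_0 - \sum m_i E_i,
\]
with $a_i > 0$. Each $E_i$ is represented by a curve, so $m_i = C \cdot
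E_i \geq 0$. It follows that $C_0^2 \geq 0$ and $\omega_0(C_0) > 0$.
Liu \cite{liu} proved that $K_0^2 \geq 0$ and $K_0 \cdot [\omega_0]
\geq 0$. Thus $K_0$ and $C_0$ lie in the closure of the same positive
cone, and $K \cdot C = K_0 \cdot C_0 + \sum m_i \geq 0$. This is again
a contradiction.
\end{proof}

Return to our admissible configuration. Adding one point to $M
\setminus \Sk$ for each component of $\Gamma$ produces an orbifold with
singularities $\C^2/G$. Let $\hat M$ be its minimal resolution, $Z
\subset \hat M$ the exceptional locus, and $\hat W_1$ the part of $\hat
M$ which replaces $W_1$. So $\hat M \setminus Z = M \setminus \Sk$.
Give $\hat M$ a symplectic form which is K\"ahler on $\hat W_1$ and
equal to $\omega$ outside a small neighbourhood of $Z$. Any compatible
almost complex structure $J$ on $M \setminus \Sk$ which is standard on
$W_1 \setminus \Sk$ extends to a compatible one on $\hat M$.

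\begin{lemma} \label{th:nocurves}
After making $W_1$ smaller, there is such a $J$ for which every
nonconstant holomorphic sphere in $\hat M$ either lies in $Z$, or
covers an embedded sphere of square $-1$ disjoint from $\hat W_1$.
\end{lemma}

\begin{proof}
By (\ref{sec:model}) there is a diffeomorphism $\hat M \cong M$ which
is the identity outside $W_1$. It takes the classes of the components
of $Z$ into the span of the $[L_i]$. In particular, $\hat M$ is not
rational or ruled, by Lemma \ref{th:admissible}.

A holomorphic sphere contained in $\hat W_1$ projects to a point in
$\C^2/G$, so it lies in $Z$ or is constant. Choose $J$ generically
outside $W_1$. Then all other simple spheres $C$ are regular
\cite{mcduff-salamon}, which means that $2c_1(C) - 2 \geq 0$. By Lemma
\ref{th:spheres} they are embedded, with square $-1$. Up to sign, their
classes are exceptional classes of $M$. Admissibility now says that $C$
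has zero intersection number with each component of $Z$, so $C \cap Z =
\emptyset$ by positivity of intersections. There are only finitely many
exceptional classes, and at most one such $C$ in each. Hence we can
shrink $W_1$ so as to avoid them all.
\end{proof}

From now on $J$ and $W_1$ are fixed, and we write $S = \{1/2 \leq \rho
\leq 1\}$.

\subsection \label{sec:confine}
The next lemma says that the shell $S$ acts as a barrier.

\begin{lemma} \label{th:confine}
For every $T>0$ there is an $\eta \in (0,1/2)$ with the following
property. Let $\Sigma$ be a compact connected Riemann surface of genus
zero, possibly with boundary. Let $u: \Sigma \to M \setminus \Sk$ be a
nonconstant $J$-holomorphic map of area $\leq T$, such that
$u(\partial\Sigma) \subset W_\eta$. Then $u(\Sigma) \cap S =
\emptyset$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples $u_\nu$ with $\eta_\nu \to 0$. We use
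target-local Gromov compactness \cite{fish}. This says that for curves
of bounded area and genus in a compact almost complex manifold, whose
boundaries lie in the boundary of the target, a subsequence converges
in Gromov's sense after an arbitrarily thin collar has been trimmed
from the target. Apply it to an exhaustion of $M \setminus \Sk$ and
pass to a diagonal subsequence, as in \cite{fish-hofer}. The limit is a
proper nodal $J$-holomorphic curve in $M \setminus \Sk$, all of whose
components have genus zero. By the monotonicity lemma, some nonconstant
component $v: \Sigma \to M \setminus \Sk$ meets $S$.

Inside $W_1 \setminus \Sk$, the image of $v$ is a closed analytic
subset of dimension one. By the Remmert--Stein theorem, it extends
analytically over the singular points. Taking the proper transform, we
get a closed irreducible holomorphic curve $C \subset \hat M$, which
meets $\hat W_1$ and is not contained in $Z$.

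The map $v$ lifts to a proper holomorphic map, of some degree $n>0$,
from $\Sigma$ to the normalization of $C$ with finitely many points
removed. If $C$ had positive genus, two loops on it with intersection
number $1$ would pull back to cycles in $\Sigma$ with intersection
number $n$. This is impossible on a surface of genus zero. So $C$ is a
sphere, in contradiction to Lemma \ref{th:nocurves}.
\end{proof}

Given $T$, take $\eps \leq \eta/3$. Call an almost complex structure on
$M$ {\em adapted} if it is compatible with $\omega$ and equals $J$
outside $W_\eps$. Consider a nonconstant sphere, disc or strip of area
$\leq T$, holomorphic for a possibly domain-dependent adapted
structure, whose boundary values and limits lie in $W_\eps$. Choose a
regular value $r \in (2\eps,3\eps)$ of $\rho$ along it. Applying Lemma
\ref{th:confine} to the components of the preimage of $M \setminus
\mathit{int}(W_r)$, we see that the curve avoids $S$. So if it meets
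$W_\eps$, it lies in $W_{1/2}$.

Since $W$ is exact, there are two consequences for an adapted structure
and areas $\leq T$. There are no nonconstant discs with boundary on a
Lagrangian sphere in $W_\eps$. And all nonconstant spheres lie outside
$W_1$, and have positive Chern number.

\subsection
We turn to the proof of Proposition \ref{th:open}. Here $\Lambda_0$ can
be taken over $\F_2$. We use Lagrangian Floer theory in $M$ only below
the energy level $T$, where no discs appear.

Let $V_0,V_1 \subset M$ be transverse Lagrangian spheres, equipped with
compatible almost complex structures $J_0,J_1$. Assume that, in area
$\leq T$, there are no nonconstant $J_i$-holomorphic discs with
boundary on $V_i$, and that the nonconstant $J_i$-holomorphic spheres
avoid $V_i$ and have positive Chern number. For a generic path $J_t$
between $J_0$ and $J_1$, counting strips with weight $q^{\text{area}}$
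gives a complex over $\Lambda_0/q^T$.

Now move the {\em pair} $(V_1,J_1)$ by a symplectic isotopy of $M$. The
assumptions continue to hold. The induced Lagrangian isotopy is exact,
since $V_1$ is a sphere; let $c$ bound its Hofer length. The equation
with moving boundary condition gives chain maps in both directions,
whose compositions are homotopic to $q^c$. This is the usual
construction (compare \cite{chekanov}), because the area of any curve
which is counted is at most the exponent of its weight, so nothing can
bubble off at the boundary. Interior bubbles are dealt with as in
\cite{hofer-salamon}. The almost complex structures depend on at most
three parameters, so there are generically no spheres with $c_1<0$, and
those with $c_1 \geq 0$ are avoided by the moduli spaces of dimension
$\leq 1$.

\begin{proof}[Proof of Proposition \ref{th:open}]
After rescaling and perturbing, we may assume that $V_0$, $V_1$ and the
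support of $\phi$ lie in the interior of $W_1$, and that $V_0$ is
transverse to $V_1$ and $\phi(V_1)$.

Fix an isotopy in $\Aut(M)$ from the identity to $\phi$, and continue
it by $(\phi^r)$, with $r$ going from $1$ to $\eps$. Along the image of
$W_1$, whose components are simply connected, the first part is
generated by Hamiltonians of bounded oscillation. The second part is
controlled by \eqref{eq:hofer}. So the resulting isotopy from
$V_1^\eps$ to $\phi^\eps(V_1^\eps) = \phi(V_1)^\eps$ has Hofer length
at most some $c$ which is independent of $\eps$. Fix $T > c+1$, and
then take $\eps$ small as in (\ref{sec:confine}).

Choose an adapted $J_0$, and use it for both $V_0^\eps$ and $V_1^\eps$.
The isotopy carries $(V_1^\eps,J_0)$ to
$(\phi(V_1)^\eps,\phi^\eps_*J_0)$, and $\phi^\eps_*J_0$ is again
adapted. Hence the Floer complexes $C$ of $(V_0^\eps,V_1^\eps)$ and
$C'$ of $(V_0^\eps,\phi(V_1)^\eps)$ can both be defined using paths of
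adapted structures. Perturbations inside $W_\eps$ are enough for
transversality, since all strips pass through its interior.

By (\ref{sec:confine}), the strips which contribute stay in $W_{1/2}$.
So $C$ and $C'$ are the Floer complexes in $W$, weighted by area and
reduced modulo $q^T$. In $W$ the area of a strip is a difference of
actions. These differences are proportional to $\eps$, and we may
assume that they are at most $1$. By Gaussian elimination,
\[
 C \cong (\Lambda_0/q^T)^n \oplus C_{\mathit{tors}}, \qquad
 C' \cong (\Lambda_0/q^T)^{n'} \oplus C'_{\mathit{tors}}.
\]
Here $n = h(V_0,V_1)$ and $n' = h(V_0,\phi(V_1))$, and the first
summands have zero differential. The second summands are sums of
two-term complexes with differential $q^\ell$, $\ell \leq 1$, so
multiplication by $q$ on them is nullhomotopic.

Let $P$ and $Q$ be the blocks of the continuation maps $C \to C'$ and
$C' \to C$ which go between the first summands. Multiplying the
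homotopy relation by $q$ removes the contribution of
$C'_{\mathit{tors}}$, and leaves
\[
 q\,QP \equiv q^{c+1} \cdot \mathit{id} \mod q^T.
\]
Since $T > c+1$, any lift of $QP$ to $\Lambda_0$ is invertible over
$\Lambda$. Hence $n \leq n'$, and by symmetry $n = n'$.
\end{proof}

\subsection
It remains to prove Proposition \ref{th:closed}. Now the configuration
is a single sphere $L$, so that $W = T^*S^2$, $G = \{\pm 1\}$, and
$\rho$ is a multiple of the length of cotangent vectors. Fix a Morse
function on $M \setminus L$ which equals $\rho$ on $W_1 \setminus L$
and is bigger than $1$ elsewhere. Let $N$ be the number of its critical
points. Given $\eps$, flatten it inside $W_{\eps/2}$ to a smooth
function $H$ on $M$, which on $W_1$ is a nondecreasing function of
$\rho$.

Let $\phi = \tau_L^{2k}$ be a model twist supported in $W_{1/2}$, and
equal to the identity near $L$. We consider \eqref{eq:floer} for
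$\phi^\eps$, with regular data of the following kind:
\begin{itemize}
\item
$H_t$ is $\delta H$ for a small $\delta>0$, plus a small perturbation
supported in $W_\eps$.
\item
$J_t$ is a small perturbation of a fixed family $J_t^0$ of adapted
structures, and equals $J$ on $W_1 \setminus W_\eps$.
\end{itemize}
The generators are the $N$ critical points outside $W_1$, and some
number $n$ of {\em inner} generators lying in $W_\eps$. Every
trajectory and every sphere has points outside $W_1 \setminus W_\eps$,
so this amount of freedom suffices for transversality.

The same data define a Floer complex in $W$ over $\F_2$. It is
generated by the inner generators, and by the maximum principle its
trajectories stay in $W_\eps$. Write $\partial_W$ for its differential,
and $d_k$ for the dimension of its homology. Then
\begin{equation} \label{eq:local-growth}
 d_k \to \infty \quad \text{as } k \to \infty.
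\end{equation}
To see this, note that $\phi^\eps$ is the time one map of a function of
$\rho$ which is constant near $L$, and whose flow at infinity goes $k$
times around the closed geodesics. So, up to duality, our group is the
Hamiltonian Floer homology of $T^*S^2$ for a slope which goes to
infinity with $k$. The direct limit of these groups is the
$\F_2$-homology of the free loop space of $S^2$
\cite{viterbo,abbondandolo-schwarz}, which is infinite-dimensional.

\begin{lemma} \label{th:no-return}
Given $T$, choose $\eps$ as in (\ref{sec:confine}). If $(H_t,J_t)$ is
sufficiently close to $(0,J_t^0)$, then every trajectory of energy
$\leq T$ between two inner generators is contained in $W_1$.
\end{lemma}

\begin{proof}
First consider a nonconstant solution $v$ of the limiting equation,
with data $(0,J_t^0)$ and energy $\leq T$. We claim that $v$ avoids
$S$. Since the energy is finite, the length of $v(s,\cdot)$ goes to
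zero as $s \to \pm\infty$. So there are two possibilities at each end.
Either $v(s,\cdot) \subset W_{2\eps}$ for arbitrarily large $|s|$, and
we cut off the cylinder at such an $s$. Or else $v$ eventually stays
outside $W_\eps$, where it is an ordinary $J$-holomorphic map, and we
remove the singularity. After that, Lemma \ref{th:confine} applies as
in (\ref{sec:confine}). Nonconstant $J_t^0$-holomorphic spheres of area
$\leq T$ avoid $S$ as well.

Suppose now that $u_\nu$ are counterexamples to the lemma, for data
converging to $(0,J_t^0)$. If the paths $u_\nu(s_\nu,\cdot)$ meet $S$,
their diameters must go to zero. Indeed, after translating by $s_\nu$,
a subsequence converges to a solution $v$ as above together with trees
of bubbles. This limit is connected and meets $S$. No nonconstant
component can meet $S$, so all the components are constant.

The function $m(s) = \max_t H(u_\nu(s,t))$ is less than $1/2$ at both
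ends, and exceeds $1$ somewhere. So there are two intervals on which
$m$ stays in $[0.6,0.9]$, going from $0.6$ to $0.9$ on one, and from
$0.9$ to $0.6$ on the other. For large $\nu$, the loops
$u_\nu(s,\cdot)$ over these intervals are very small. They therefore
lie in $S$, and both pieces of $u_\nu$ lift to cylinders in $\C^2$.
There, Floer's equation is linear:
\[
 \partial_s u + i\,\partial_t u = \kappa\delta\, u,
\]
with a real constant $\kappa \neq 0$ which depends only on the
normalization of $\rho$. The mean value $\bar u(s) = \int u(s,t)\,dt$
satisfies $d\bar u/ds = \kappa\delta\,\bar u$. Hence $|\bar u|$ is
monotone, in the same direction on both intervals. But since the loops
are small, $|\bar u|$ has to increase across one interval and decrease
across the other.
\end{proof}

\begin{proof}[Proof of Proposition \ref{th:closed}]
Fix $k$. By \eqref{eq:hofer} and \eqref{eq:depth} there is an $\ell$
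such that $q^\ell$ annihilates the torsion in the Floer homology of
$\phi^\eps$, for all $\eps$ and all data as above. Take $T>\ell$, then
$\eps$, and then $(H_t,J_t)$ as in Lemma \ref{th:no-return}. Let
$\partial$ be the Floer differential in $M$.

Modulo $q^T$, the block of $\partial$ between inner generators counts
precisely the trajectories in $W$. Because $W$ is exact and simply
connected, their weights can be removed by rescaling the generators
over $\Lambda$. So this block is congruent modulo $q^T$ to a matrix of
the same rank as $\partial_W$. Adding the other $N$ rows and $N$
columns, we find that $\partial$ is congruent modulo $q^T$ to a matrix
of rank at most $\rank \partial_W + 2N$.

The torsion of the homology is the same as that of the cokernel of
$\partial$. So all nonzero elementary divisors of $\partial$ have
valuation at most $\ell < T$, and changing $\partial$ by a multiple of
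$q^T$ cannot lower its rank. Hence $\rank \partial \leq \rank
\partial_W + 2N$, and
\[
 d(\tau_L^{2k}) = n + N - 2\,\rank \partial \geq
 n - 2\,\rank \partial_W - 3N = d_k - 3N.
\]
Since $N$ is independent of $k$, the result follows from
\eqref{eq:local-growth}.
\end{proof}

\end{document}
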